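\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\mes}{\operatorname{mes}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]

\title[Gaussian sums and time changes of nilflows]{Renormalization of
  Gaussian sums and the spectrum of time changes of Heisenberg nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that, for almost every frequency, a typical smooth time change
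  of a Heisenberg nilflow has countable Lebesgue spectrum. The proof
  rests on exact renormalization formulas for Gaussian exponential sums.
  \vskip.4cm
  \par\noindent\textsc{R{\'e}sum{\'e}.}
  Pour presque toute fr{\'e}quence, un changement de temps lisse typique
  d'un nilflot de Heisenberg a un spectre de Lebesgue d{\'e}nombrable.
  La preuve repose sur la renormalisation exacte des sommes gaussiennes.
\end{abstract}
\maketitle

Let $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. For $\alpha$ irrational and $\beta$
real, consider the skew shift
\begin{equation*}
  T_{\alpha,\beta}(x,y)=(x+\alpha,\,y+x+\beta),\qquad (x,y)\in\T^2 .
\end{equation*}
Let $M$ be the quotient of $\T^2\times\R$ by
$(p,s+1)\sim(T_{\alpha,\beta}p,s)$. The manifold $M$ is the Heisenberg
nilmanifold, and, up to a constant factor of speed, the fields $\partial_s$
obtained in this way generate all its minimal nilflows (see~\cite{AFU}). A
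smooth function $h>0$ on $M$ defines the \emph{time change} generated by
$h^{-1}\partial_s$, which preserves the measure $h\,dp\,ds$.

Avila, Forni and Ulcigrai~\cite{AFU} proved that, in a dense class, all
non-trivial time changes are mixing, and raised the question of their
spectral type: is it singular, or is it Lebesgue? We answer this question
for typical time changes. We say that a flow has \emph{countable Lebesgue
spectrum} if, on the orthogonal complement of the invariant functions, its
spectral type is Lebesgue and its multiplicity is infinite almost
everywhere.

Let $d_1,d_2,\dots$ be the partial quotients of $\alpha$, and put
\begin{equation*}
  \eta_\alpha(\rho)=\limsup_{L\to\infty}\frac1L
  \sum_{l\le L,\ d_l>\rho/16}\ln d_l,\qquad
  \Ac=\{\alpha:\ \lim_{\rho\to\infty}\eta_\alpha(\rho)=0\}.
\end{equation*}
The set $\Ac$ contains all numbers of bounded type. By the ergodic theorem
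for the Gauss map, it has full measure, and $\eta_\alpha$ is the same
function for almost all $\alpha$. Our main result is

\begin{Th}\label{th:nil}
  Let $\alpha\in\Ac$. There is a finite dimensional space $\mathcal H$ of
  smooth real functions on $M$ with the following property. For every
  smooth real $h_0$ and Lebesgue almost every $h\in h_0+\mathcal H$ such that
  $h>0$, the time change generated by $h^{-1}\partial_s$ has countable
  Lebesgue spectrum.
\end{Th}

\noindent So this property is prevalent in the sense of~\cite{HSY}; in
particular, it holds on a $C^\infty$-dense set of time changes. It is a
case of a statement about special flows. For $J\in\N$, let $\Pc_J$ be the
space of the trigonometric polynomials
\begin{equation}\label{eq:probe}
  \psi(x,y)=c+\operatorname{Re}\sum_{m=0}^{J-1}\zeta_m\,e(Jy+mx),
  \qquad c\in\R,\quad\zeta\in\C^J .
\end{equation}

\begin{Th}\label{th:special}
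  For every $\alpha\in\Ac$, there is $J\in\N$ such that the following
  holds. Let $T$ be an automorphism of a standard probability space
  $(\Omega,\mu)$, let $\pi:\Omega\to\T^2$ be a measure preserving map with
  $\pi\circ T=T_{\alpha,\beta}\circ\pi$, and let $\Phi^*\in L^1(\Omega)$ be
  real. Then, for almost every $\psi\in\Pc_J$ such that
  $\Phi=\Phi^*+\psi\circ\pi$ has a positive essential infimum, the special
  flow over $T$ under $\Phi$ has countable Lebesgue spectrum.

  A single $J$ serves for almost all $\alpha$.
\end{Th}

\noindent Taking $T=T_{\alpha,\beta}$ and $\Phi^*=0$, one gets examples
whose roof is a trigonometric polynomial. Theorem~\ref{th:special} also
covers time changes of the nilflows of any step that have the flow
$\partial_s$ on $M$ as a factor. We do not prove that \emph{every}
non-trivial time change has Lebesgue spectrum, and we do not compute $J$.

The closest earlier result is due to Forni and Kanigowski~\cite{FoKa}. For
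generic time changes, they obtained polynomial decay of correlations, with
a small exponent, for frequencies of bounded type, and a slower decay for
almost all frequencies. These rates do not decide the spectral type. For
general nilflows, mixing was proved in~\cite{AFRU}. Lebesgue spectrum is
known for time changes of horocycle flows and for some flows on surfaces
(\cite{FU,Ti,FFK}). We know of no earlier example among smooth time changes
of nilflows.

The two theorems follow from an estimate on exponential sums. Let
$Z_n(p)\in\C^J$ be the vector of the ergodic sums
$\sum_{0\le k<n}f(T_{\alpha,\beta}^kp)$ of the functions
$f(x,y)=e(Jy+mx)$, $0\le m<J$.

\begin{Th}\label{th:trans}
  There is $\delta>0$ such that, for every $\alpha\in\Ac$, one can find
  $J$, depending only on $\eta_\alpha$, for which
  \begin{equation*}
    \sum_{N\le n<2N}\mes\left\{(p,p')\in\T^2\times\T^2:\
    |Z_n(p)-Z_n(p')|\le\ln N\right\}\le N^{-\delta}
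  \end{equation*}
  for all large $N$.
\end{Th}

\noindent Up to phase factors, the coordinates of $Z_n$ are Gaussian sums
\begin{equation*}
  S(n,a,b)=\sum_{0\le k<n}e\left(-\frac{ak^2}2+kb\right).
\end{equation*}
We treat them following Fedotov and Klopp~\cite{FK}. Their idea is to make
the renormalization of Hardy and Littlewood~\cite{HL} exact by means of a
special function, and to follow it along the continued fraction of $a$. We
use their formula to bound short sums with no logarithmic loss; this is
what allows $J$ to stay fixed as $n$ grows. We then use an exact formula of
the same kind, for weighted sums, to bound the order to which
$S(n,a,\cdot)$ can vanish, \emph{however large} the partial quotients are.
Exactness is needed here, because we cancel the leading terms and read the
lower bound from a much smaller one.

Some other ideas are borrowed. Small values of ergodic integrals were
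estimated through analyticity in~\cite{FoKa}, with an exponent that
deteriorates when the partial quotients are unbounded. Proving absolute
continuity by averaging an $L^2$ norm over parameters is a classical device
(see e.g.~\cite{PS}). Our argument for the multiplicity is a variant of the
criterion of~\cite{FFK}.

Section~\ref{sec:special} introduces our special function, and
section~\ref{sec:ren} contains the renormalization formulas. They are
applied to small values of Gaussian sums in section~\ref{sec:small}, and to
the almost orthogonality of the increments of $Z_n$ in
section~\ref{sec:orth}. Theorem~\ref{th:trans} is proved in
section~\ref{sec:trans}, and the two spectral theorems in
section~\ref{sec:spec}.

We write $\|x\|$ for the distance from $x$ to $\Z$, and
\begin{equation*}
  \omega_a(V)=\min_{1\le\ell\le V}\|\ell a\|.
\end{equation*}
The letters $c$ and $C$ without indices denote absolute positive constants
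unless stated otherwise.

\section{The special function $\Psi$}\label{sec:special}

Let $\Wc$ be the space of the functions $w\in C^2([0,1],\C)$ such that
$w(0)=w(1)=0$. For $w\in\Wc$ and real $\xi,\lambda$, put
\begin{equation*}
  \Psi_w(\xi,\lambda)=\int_0^1w(t)\,e\left(\frac{\lambda t^2}2+\xi t\right)dt,
  \qquad D w(t)=-\frac{w'(t)}{2\pi i}-\lambda t\,w(t).
\end{equation*}

\begin{Le}\label{le:psi}
  For $w\in\Wc$ and $|\lambda|\le\Lambda$, one has
  \begin{gather}
    \label{eq:shift}
    \xi\,\Psi_w(\xi,\lambda)=\Psi_{Dw}(\xi,\lambda),\\
    \label{eq:decay}
    |\Psi_w(\xi,\lambda)|\le C(\Lambda)\,\|w\|_{C^2}\,(1+\xi^2)^{-1}.
  \end{gather}
\end{Le}

\begin{proof}
  Integrate $e(\xi t)$ by parts, once for~\eqref{eq:shift} and twice
  for~\eqref{eq:decay}. The first integration gives no boundary terms.
\end{proof}

\noindent For a suitable weight, only one end point matters when $\xi$ is
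large.

\begin{Pro}\label{pro:as}
  Fix $\nu\in\N$ and let $w(t)=t^\nu(1-t)^{\nu+1}$. For
  $|\xi|\ge\max(1,2|\lambda|)$,
  \begin{equation*}
    \Psi_w(\xi,\lambda)=\frac{\nu!}{(-2\pi i\xi)^{\nu+1}}+O(|\xi|^{-\nu-2}),
  \end{equation*}
  where the implied constant depends only on $\nu$.
\end{Pro}

\begin{proof}
  Let $\phi(t)=\lambda t^2/2+\xi t$ and $Lu=-\left(u/(2\pi i\phi')\right)'$.
  Then
  \begin{equation*}
    \int_0^1u\,e(\phi)\,dt=\left[\frac{u\,e(\phi)}{2\pi i\phi'}\right]_0^1
    +\int_0^1Lu\;e(\phi)\,dt .
  \end{equation*}
  On $[0,1]$, each derivative of $1/\phi'$ is $O(1/|\xi|)$. Hence
  $L^jw=O(|\xi|^{-j})$. For $j\le\nu$, the function $L^jw$ vanishes to
  order $\nu-j$ at $0$ and to order $\nu+1-j$ at $1$, and
  $L^\nu w(0)=\nu!\,(-2\pi i\xi)^{-\nu}$. Apply the identity to $u=L^jw$
  for $0\le j\le\nu+1$. The boundary terms vanish for $j<\nu$ and give the
  leading term for $j=\nu$. What remains is $O(|\xi|^{-\nu-2})$.
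\end{proof}

\section{Exact renormalization formulas}\label{sec:ren}

\subsection{Sums with a sharp cut-off}

We recall Theorem~2.1 of~\cite{FK}. For $0<a<1$ and $-1/2<b\le1/2$,
\begin{equation}\label{eq:FK}
  \begin{split}
    S(n,a,b)=\frac{e(-1/8)}{\sqrt a}\bigg[&e\left(\frac{b^2}{2a}\right)
    \overline{S([an],\{1/a\},b_1)}\\
    &+e\left(-\frac{an^2}2+nb\right)\Fc(\{an\}-b,a)-\Fc(-b,a)\bigg].
  \end{split}
\end{equation}
Here $b_1\in(-1/2,1/2]$ is congruent to $-b/a+[1/a]/2$ modulo $1$, and
$\Fc$ is an explicit contour integral. By Lemma~1.1 and Proposition~1.1
of~\cite{FK}, $\Fc$ is bounded on $[-1/2,3/2]\times(0,1)$. Iteration gives
the following bound, which goes back to~\cite{HL}.

\begin{Cor}\label{cor:upper}
  For $a$ irrational, $b$ real and $1\le n\le V$, one has
  \begin{equation*}
    |S(n,a,b)|\le C\,\omega_a(V)^{-1/2}.
  \end{equation*}
\end{Cor}

\begin{proof}
  Adding an integer to $a$ amounts to changing $b$, so we may assume
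  $0<a<1$. Let $a_0=a$ and $a_{l+1}=\{1/a_l\}$, and let $L$ be the least
  index with $a_0\cdots a_L\,n<1$. After $L+1$ applications
  of~\eqref{eq:FK}, the renormalized sum is empty. As $a_la_{l+1}<1/2$,
  \begin{equation*}
    |S(n,a,b)|\le C\sum_{l=0}^L(a_0\cdots a_l)^{-1/2}
    \le C'(a_0\cdots a_L)^{-1/2}.
  \end{equation*}
  If $p_l/q_l$ are the convergents of $a$, then
  $a_0\cdots a_L=|q_La-p_L|$ and $q_L\le(a_0\cdots a_{L-1})^{-1}\le n$. So
  $a_0\cdots a_L\ge\omega_a(V)$.
\end{proof}

\subsection{Weighted sums}

For a weight in $\Wc$, one can pass to a rational approximation of $a$ in
a single step. The method of proof is classical (compare~\cite{FJK}).

\begin{Th}\label{th:ren}
  Let $a=p/q+\varepsilon$ with $p,q$ coprime and $q\ge1$, and let $b\in\R$,
  $n\in\N$. Put
  \begin{equation*}
    R=n/q,\qquad\lambda=-\varepsilon n^2,\qquad\theta=\{q(b-p/2)\}.
  \end{equation*}
  There are numbers $g_h$ of modulus one such that, for all $w\in\Wc$,
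  \begin{equation}\label{eq:ren}
    \sum_{0\le k<n}w\left(\frac kn\right)e\left(-\frac{ak^2}2+kb\right)
    =\frac n{\sqrt q}\sum_{h\in\Z}g_h\,\Psi_w(R(\theta-h),\lambda).
  \end{equation}
\end{Th}

\begin{proof}
  The sequence $s(k)=e(-pk(k-q)/(2q))$ has period $q$ and satisfies
  $s(k+j)=s(k)s(j)e(-pkj/q)$. Let $G(m)=\sum_{k\bmod q}s(k)e(mk/q)$. Then
  \begin{equation*}
    |G(m)|^2=\sum_{j\bmod q}s(j)e(mj/q)\sum_{k\bmod q}e(-pkj/q)=q .
  \end{equation*}
  Write $q(b-p/2)=m_0+\theta$. The left side of~\eqref{eq:ren} is
  $\sum_ks(k)u(k)$, where
  \begin{equation*}
    u(y)=\one_{[0,n]}(y)\,w(y/n)\,
    e\left(-\varepsilon y^2/2+(m_0+\theta)y/q\right).
  \end{equation*}
  This function is continuous, and its Fourier transform
  $\hat u(\xi)=\int u(y)e(-\xi y)\,dy$ is $O(\xi^{-2})$. Insert
  $s(k)=q^{-1}\sum_{m\bmod q}G(m)e(-mk/q)$ and apply the Poisson formula.
  This yields $q^{-1}\sum_{m\in\Z}G(m)\hat u(m/q)$. Finally,
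  $\hat u((m_0+h)/q)=n\Psi_w(R(\theta-h),\lambda)$, and we take
  $g_h=G(m_0+h)/\sqrt q$.
\end{proof}

\section{Small values of the exponential sums}\label{sec:small}

The aim of this section is

\begin{Pro}\label{pro:small}
  There is an absolute constant $\sigma\in(0,1)$ with the following
  property. If $\omega_a(V)\ge V^{-1-o(1)}$ as $V\to\infty$, then, for all
  large $n$,
  \begin{equation*}
    \mes\{b\in\T:\ |S(n,a,b)|\le n^{1/4}\}\le n^{-\sigma}.
  \end{equation*}
\end{Pro}

\noindent It will be important that $\sigma$ does not depend on $a$. We
first bound the renormalized sum from below.

\begin{Le}\label{le:lower}
  There are $K\in\N$ and $c>0$ such that the following holds. Let $R\ge2$,
  $|\lambda|\le2R$, $0\le\theta\le1$, and let $|g_h|=1$ for $h\in\Z$. Then
  there is a polynomial $w\in\Wc$, of degree at most $K$ and with
  coefficients of modulus at most one, such that
  \begin{equation*}
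    \Sigma(w):=\sum_{h\in\Z}g_h\,\Psi_w(R(\theta-h),\lambda)
    \quad\text{satisfies}\quad|\Sigma(w)|\ge cR^{-K}.
  \end{equation*}
\end{Le}

\begin{proof}
  \emph{Large $R$.} Let $P(h)=\prod_{j=-5}^4(h-j)$. Fix an integer
  $\nu\ge12$ so large that
  \begin{equation}\label{eq:nu}
    \sum_{|h|\ge6}|P(h)|\,(5/|h|)^{\nu+1}\le P(5)/2 .
  \end{equation}
  Put $w_0=t^\nu(1-t)^{\nu+1}$ and $w=P(\theta-D/R)\,w_0$. The operator $D$
  raises the degree by at most one, and lowers the order of vanishing at
  $0$ and at $1$ by at most one. So $w\in\Wc$ is a polynomial of degree at
  most $2\nu+11$. Its coefficients are bounded by an absolute constant,
  since $|\lambda|/R\le2$. By~\eqref{eq:shift},
  \begin{equation*}
    \Sigma(w)=\sum_{h\in\Z}g_h\,P(h)\,\Psi_{w_0}(R(\theta-h),\lambda).
  \end{equation*}
  The terms with $-5\le h\le4$ have disappeared. For the others,
  $|R(\theta-h)|\ge4R\ge2|\lambda|$, and Proposition~\ref{pro:as} gives
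  \begin{equation*}
    |\Sigma(w)|=\frac{\nu!}{(2\pi R)^{\nu+1}}
    \left|\sum_{h\notin[-5,4]}\frac{g_hP(h)}{(\theta-h)^{\nu+1}}\right|
    +O(R^{-\nu-2}).
  \end{equation*}
  For $|h|\ge6$, one has $|\theta-5|/|\theta-h|\le5/|h|$. By~\eqref{eq:nu},
  the last sum is therefore at least half of its term $h=5$ in modulus.
  Thus $|\Sigma(w)|\ge cR^{-\nu-1}$ for $R\ge R_0$, where $R_0$ is
  absolute. Dividing $w$ by a constant settles this case.

  \emph{Bounded $R$.} For $2\le R\le R_0$, the parameters
  $(R,\lambda,\theta,(g_h))$ range over a set that is compact in the
  product topology. By~\eqref{eq:decay}, $\Sigma(w)$ is continuous in the
  parameters, and is a continuous linear form in $w\in\Wc$.

  This form is never zero. Indeed, as $1/R\le1/2$, we can convolve
  $R\,\one_{[1/4,\,1/4+1/R]}$ with a smooth bump of integral one so as to
  get $u\in C_0^\infty(0,1)$. Then $\hat u(0)=1$, and $\hat u(Rh)=0$ for
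  all integers $h\neq0$. For $w=u\,e(-\lambda t^2/2-R\theta t)$, one has
  $\Sigma(w)=g_0$.

  Polynomials are dense in $\Wc$. So, for each value of the parameters,
  some polynomial $w\in\Wc$ has $\Sigma(w)\ne0$. By compactness, finitely
  many polynomials suffice, with a uniform lower bound for $|\Sigma(w)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:small}]
  Write $S(b)=S(n,a,b)$, fix a small $\epsilon>0$, and let $n$ be large.
  By Dirichlet's theorem, there are coprime $p,q$ with $1\le q\le n/2$ and
  $|qa-p|\le2/n$. In Theorem~\ref{th:ren}, we then have $R\ge2$ and
  $|\lambda|\le2R$. Since $\omega_a(q)\le2/n$, the hypothesis gives
  $R=n^{o(1)}$.

  If $w$ is a polynomial of degree at most $K$, the left side
  of~\eqref{eq:ren} is a linear combination of the numbers
  $(2\pi in)^{-j}S^{(j)}(b)$, $0\le j\le K$, with the coefficients of $w$.
  So Lemma~\ref{le:lower} shows that, for every $b$, there is $j\le K$
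  with
  \begin{equation}\label{eq:jet}
    |S^{(j)}(b)|\ge n^{j+1/2-\epsilon}.
  \end{equation}
  On the other hand, Corollary~\ref{cor:upper} and summation by parts give
  $|S^{(j+1)}|\le n^{j+3/2+\epsilon}$ everywhere, for all $j\le K$.

  Cut $\T$ into $O(n^{1+3\epsilon})$ arcs of length at most
  $n^{-1-3\epsilon}$. On each arc, apply~\eqref{eq:jet} at one point. We
  obtain $j\le K$ and a real $\varphi$ such that
  $u=\operatorname{Re}(e(\varphi)S)$ satisfies
  $u^{(j)}\ge n^{j+1/2-\epsilon}/2$ on the whole arc. If $j=0$, then
  $|S|>n^{1/4}$ on the arc. If $j\ge1$, we use the van der Corput sublevel
  estimate (see~\cite{CCW}): when $u^{(j)}\ge A>0$ on an interval, the set
  where $|u|\le B$ has measure at most $C_j(B/A)^{1/j}$. It bounds the
  contribution of the arc by $Cn^{-1-(1/4-\epsilon)/K}$. Summing over the
  arcs and taking $\epsilon$ small, we get the result with $\sigma=1/(5K)$.
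\end{proof}

\section{Estimates on families of exponential sums}\label{sec:orth}

From now on, $\rho\ge32$ is an integer and
\begin{equation*}
  J=\rho^5,\qquad\omega=\omega_\alpha .
\end{equation*}
For a compactly supported function $w$ on $\R$ and $x\in\T$, define
$X(w,x)\in\C^J$ by
\begin{equation*}
  X(w,x)_m=\frac1{\sqrt J}\sum_{k\in\Z}w\left(k+\frac mJ\right)
  e\left(J\left(\frac{\alpha k^2}2+kx\right)+m(x+k\alpha)\right),
\end{equation*}
where $0\le m<J$. For an interval $I=[n,n')$ with integer end points, write
$X_I(x)=X(\one_I,x)$, and put $X_n=X_{[0,n)}$. Computing the iterates of
$T_{\alpha,\beta}$, one finds
\begin{equation}\label{eq:ZX}
  Z_n(x,y)_m=\sqrt J\;e\left(Jy+m(\alpha/2-\beta)\right)
  X_n(x+\beta-\alpha/2)_m .
\end{equation}

Call an index $j\ge1$ \emph{regular} if $j\ge10$ and $U=\rho^j$ satisfies
\begin{equation}\label{eq:reg}
  \omega(4U)\ge\frac1{\rho U}\quad\text{and}\quad
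  \omega(U/J)\ge\frac J{\rho U}.
\end{equation}
With the same $U$, let
\begin{equation*}
  B_j=\{z\in\T:\ \|z+\ell\alpha\|<\rho^{-3}/U
  \text{ for some }\ell\in\Z,\ |\ell|\le2U\}.
\end{equation*}
At a regular scale, the increments of $X_n$ are almost orthogonal.

\begin{Pro}\label{pro:orth}
  Let $j$ be regular and $U=\rho^j$. Let $I$ and $I'$ be intervals with
  integer end points, both contained in one interval of length $U$. Then,
  for all $x$,
  \begin{equation*}
    \langle X_I(x),X_{I'}(x)\rangle=|I\cap I'|+O(U/\rho^2),
  \end{equation*}
  and, if $x-x'\notin B_j$,
  \begin{equation*}
    \langle X_I(x),X_{I'}(x')\rangle=O(U/\rho^2).
  \end{equation*}
  The implied constants are absolute.
\end{Pro}

\begin{proof}
  \emph{Smoothing.} Let $H=U/J^2$, which is an integer, and
  $w_I=H^{-1}\int_0^H\one_{I+h}\,dh$. Each coordinate of
  $\sqrt J\,(X(w_I,x)-X_I(x))$ is an average of differences of two sums. Up
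  to phase factors, these are Gaussian sums with $a=-J\alpha$ and at most
  $H$ terms. Now $\omega_{J\alpha}(H)\ge\omega(JH)=\omega(U/J)\ge\rho^4/U$.
  So Corollary~\ref{cor:upper} gives
  \begin{equation}\label{eq:smooth}
    |X(w_I,x)-X_I(x)|\le C\sqrt U/\rho^2 .
  \end{equation}
  It suffices to prove the two estimates for the smoothed vectors. Indeed,
  the first one then bounds their norms by $C\sqrt U$,
  and~\eqref{eq:smooth} allows us to remove the smoothing.

  \emph{Differencing.} Put $z=x-x'$ and $v_\ell(s)=w_I(s+\ell)w_{I'}(s)$.
  Expanding the product and setting $r=Jk+m$, we get
  \begin{gather*}
    \langle X(w_I,x),X(w_{I'},x')\rangle=\sum_{|\ell|\le2U}
    e\left(J\left(\frac{\alpha\ell^2}2+\ell x\right)\right)
    A_\ell(z+\ell\alpha),\\
    A_\ell(t)=\frac1J\sum_{r\in\Z}v_\ell(r/J)\,e(rt).
  \end{gather*}
  The total variation of $v_\ell$ is $O(1)$, and that of $v_\ell'$ is
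  $O(1/H)$. Summing by parts once or twice, and using $J^2H=U$, we obtain
  \begin{equation*}
    |A_\ell(t)|\le C\min\left(\frac1{J\|t\|},\frac1{U\|t\|^2}\right).
  \end{equation*}
  By~\eqref{eq:reg}, the points $z+\ell\alpha$, $|\ell|\le2U$, are at mutual
  distances at least $1/(\rho U)$. Hence those that satisfy
  $\|z+\ell\alpha\|\ge\rho^{-3}/U$ contribute at most
  \begin{equation*}
    C\,\frac{\rho^3U}J+C\sum_{k\ge1}
    \min\left(\frac{\rho U}{Jk},\frac{\rho^2U}{k^2}\right)
    \le C'\,\frac U{\rho^2}.
  \end{equation*}
  If $z\notin B_j$, these are all the points. If $z=0$, only $\ell=0$ is
  left, and $A_0(0)=|I\cap I'|+O(H)$.
\end{proof}

\section{The proof of Theorem~\ref{th:trans}}\label{sec:trans}

\subsection{Reduction to two counting lemmas}

Let $L\in\N$. Denote by $\mathfrak n(L)$ the number of indices $j\le L$
that are not regular, and by $\mathfrak b(L,z)$ the number of regular
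$j\le L$ such that $z\in B_j$. The first lemma counts the times at which
two paths are close, up to a phase factor.

\begin{Le}\label{le:count}
  Let $\rho$ exceed a suitable absolute constant. For $r\ge1$ and
  $x,x'\in\T$, put
  \begin{equation*}
    E(x,x')=\Big\{0\le n<\rho^L:\
    \min_{|\lambda|=1}|X_n(x)-\lambda X_n(x')|\le r\Big\}.
  \end{equation*}
  Then
  \begin{gather}
    \label{eq:count2}
    \#E(x,x')\le400\rho r^2\,2^L\rho^{\mathfrak n(L)+\mathfrak b(L,x-x')},\\
    \label{eq:count1}
    \#\{0\le n<\rho^L:\ |X_n(x)|\le r\}\le400\rho r^2\rho^{\mathfrak n(L)}.
  \end{gather}
\end{Le}

\noindent The second one shows that the exceptional scales cost little.

\begin{Le}\label{le:scales}
  For an absolute constant $C_0$, one has
  \begin{equation*}
    \limsup_{L\to\infty}\frac{\mathfrak n(L)}L\le C_0\,\eta_\alpha(\rho)
    \qquad\text{and}\qquad
    \int_\T\rho^{\mathfrak b(L,z)}\,dz\le3^L .
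  \end{equation*}
\end{Le}

Let us deduce Theorem~\ref{th:trans}. Put $\gamma=\sigma/4$, with $\sigma$
from Proposition~\ref{pro:small}. As $\alpha\in\Ac$, we can fix $\rho$ so
large that Lemma~\ref{le:count} applies and
\begin{equation*}
  C_0\,\eta_\alpha(\rho)+\frac{\ln6}{\ln\rho}<\frac\gamma2 .
\end{equation*}
This choice depends only on $\eta_\alpha$. In the rest of this subsection,
constants may depend on $\rho$. Let $N$ be large, and let $L$ be the least
integer with $\rho^L\ge2N$. By Lemma~\ref{le:scales},
\begin{equation}\label{eq:loss}
  6^L\rho^{\mathfrak n(L)}\le CN^{\gamma/2}.
\end{equation}

Let $x,x'\in\T$ and $\lambda$ on the unit circle be independent and
uniformly distributed, and let $r=\ln N$. By~\eqref{eq:ZX}, the sum in
Theorem~\ref{th:trans} is at most the expected number of $n\in[N,2N)$ such
that
\begin{equation}\label{eq:event}
  |X_n(x)-\lambda X_n(x')|\le r .
\end{equation}
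We distinguish two cases.

\begin{itemize}
\item Suppose $|X_n(x')|\ge N^\gamma$. For fixed $x$ and $x'$, the values
  of $\lambda$ satisfying~\eqref{eq:event} form a set of diameter at most
  $2rN^{-\gamma}$, which is empty unless $n\in E(x,x')$.
  By~\eqref{eq:count2}, Lemma~\ref{le:scales} and~\eqref{eq:loss}, the
  expected number of such $n$ is at most
  \begin{equation*}
    CrN^{-\gamma}\cdot r^2\,6^L\rho^{\mathfrak n(L)}\le C'r^3N^{-\gamma/2}.
  \end{equation*}
\item Suppose $|X_n(x')|<N^\gamma$. Then~\eqref{eq:event} implies
  $|X_n(x)|\le2N^\gamma$. Looking at the coordinate $m=0$, we also get
  \begin{equation*}
    |S(n,-J\alpha,Jx')|\le\sqrt JN^\gamma\le n^{1/4}.
  \end{equation*}
  For $\alpha\in\Ac$, one has $\ln d_l=o(l)$, and so
  $\omega_{J\alpha}(V)\ge\omega(JV)\ge V^{-1-o(1)}$. By
  Proposition~\ref{pro:small}, the condition on $x'$ thus has probability
  at most $N^{-\sigma}$ for each $n$. As $x$ and $x'$ are independent,
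  \eqref{eq:count1} and~\eqref{eq:loss} bound the expected number of such
  $n$ by
  \begin{equation*}
    CN^{-\sigma}N^{2\gamma}N^{\gamma/2}=CN^{-3\gamma/2}.
  \end{equation*}
\end{itemize}
Theorem~\ref{th:trans} follows with $\delta=\gamma/3$.\qed

\subsection{Proof of Lemma~\ref{le:count}}

Let $j$ be regular, and suppose that $x-x'\notin B_j$ and that $U=\rho^j$
satisfies $U/\rho\ge400r^2$. We claim that no interval of length $U$
contains three points $n_0<n_1<n_2$ of $E(x,x')$ with both gaps at least
$U/\rho$.

Assume the contrary, and choose $\lambda_0,\lambda_1,\lambda_2$ of modulus
one with $|X_{n_k}(x)-\lambda_kX_{n_k}(x')|\le r$. Put $I_1=[n_0,n_1)$,
$I_2=[n_1,n_2)$ and
\begin{equation*}
  v_1=X_{I_1}(x)-\lambda_0X_{I_1}(x'),\qquad
  v_2=X_{I_2}(x)-\lambda_2X_{I_2}(x').
\end{equation*}
Subtracting the relations for consecutive values of $k$, we get
\begin{equation*}
  |v_1-(\lambda_1-\lambda_0)X_{n_1}(x')|\le2r,\qquad
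  |v_2-(\lambda_2-\lambda_1)X_{n_1}(x')|\le2r .
\end{equation*}
So $v_1$ and $v_2$ lie within $2r$ of one complex line through the origin.
On the other hand, Proposition~\ref{pro:orth} gives
\begin{equation*}
  |v_k|^2=2|I_k|+O(U/\rho^2),\qquad\langle v_1,v_2\rangle=O(U/\rho^2).
\end{equation*}
For $\rho$ large, this yields $|v_k|\ge\sqrt{U/\rho}\ge20r$ and
$|\langle v_1,v_2\rangle|\le|v_1||v_2|/2$. But the component of $v_k$
orthogonal to the line has norm at most $|v_k|/10$. This forces
$|\langle v_1,v_2\rangle|\ge0.98\,|v_1||v_2|$, a contradiction.

By the claim, the part of $E(x,x')$ that lies in an interval of length
$\rho^j$ is covered by two intervals of length $\rho^{j-1}$. For any other
$j$, it is trivially covered by $\rho$ such intervals. Start from
$[0,\rho^L)$ and refine the cover as long as $\rho^{j-1}\ge400r^2$. The
final intervals contain at most $400\rho r^2$ integers each. This
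proves~\eqref{eq:count2}.

For~\eqref{eq:count1}, let $j$ be regular with $U/\rho\ge400r^2$. Two
points of the set at a distance between $U/\rho$ and $U$ would give an
interval $I$ with $|X_I(x)|\le2r$. Proposition~\ref{pro:orth} gives
$|X_I(x)|^2\ge U/(2\rho)$, so this is impossible. One interval of length
$\rho^{j-1}$ therefore suffices at each such step, and we conclude as
before.\qed

\subsection{Proof of Lemma~\ref{le:scales}}

Let $q_l$ be the denominators of the convergents of $\alpha$. If $j\ge10$
is not regular, then $V\omega(V)<4/\rho$ for $V=4\rho^j$ or for
$V=\rho^j/J$. Take $l$ with $q_l\le V<q_{l+1}$. Since
$\omega(V)>1/(2q_{l+1})$, we have $q_{l+1}/q_l>\rho/8$, and hence
$d_{l+1}>\rho/16$. A given $l$ arises from at most
\begin{equation*}
  2\left(1+\frac{\ln(d_{l+1}+1)}{\ln\rho}\right)
  \le C\,\frac{\ln d_{l+1}}{\ln\rho}
\end{equation*}
values of $j$. Moreover, $l+1\le CL\ln\rho$ when $j\le L$, because $q_l$
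grows at least exponentially. Summing over $l$ proves the first estimate.

For $j$ regular, $B_j$ consists of $4\rho^j+1$ arcs of length
$2\rho^{-j-3}$. Their total length is less than $2/\rho$, and their centers
are at mutual distances at least $\rho^{-j-1}$. Let $j<j'$ be regular and
$g=j'-j$. An arc of $B_j$ meets at most $1+4\rho^{g-2}$ arcs of $B_{j'}$.
The total length of these arcs is at most
\begin{equation*}
  \rho^{-g}(1+4\rho^{g-2})\le2/\rho
\end{equation*}
times the length of the arc of $B_j$. By induction, for any set $Q$ of
regular indices,
\begin{equation*}
  \mes\bigcap_{j\in Q}B_j\le(2/\rho)^{\#Q}.
\end{equation*}
Now $\rho^{\mathfrak b(L,\cdot)}\le\prod(1+\rho\one_{B_j})$, where the
product is over the regular $j\le L$. Expanding it and integrating, we get
the bound $\sum_Q2^{\#Q}\le3^L$.\qed

\section{The proof of Theorems~\ref{th:nil} and~\ref{th:special}}
\label{sec:spec}

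Theorem~\ref{th:nil} follows from Theorem~\ref{th:special}. Indeed, the
time change defined by $h$ is isomorphic to the special flow over
$T_{\alpha,\beta}$ under the return time $\int_0^1h(p,s)\,ds$. It suffices
to fix a real $\kappa\in C_0^\infty(0,1)$ of integral one and to take
$\mathcal H=\{\psi(p)\kappa(s):\ \psi\in\Pc_J\}$.

We turn to Theorem~\ref{th:special}, with $J$ given by
Theorem~\ref{th:trans}. In this section, $(c,\zeta)$ are the parameters
in~\eqref{eq:probe}. We give $\zeta$ the Gaussian law for which the real
and imaginary parts of the $\zeta_m$ are independent standard variables.
It has the same null sets as the Lebesgue measure, and we denote its
expectation by $\mathbb E$.

\subsection{Averaging over the roof}

For $n\in\Z$, let $\Phi_n$ be the ergodic sums of $\Phi$, so that
$\Phi_0=0$ and $\Phi_{n+1}=\Phi_n+\Phi\circ T^n$. Choose a countable set
$\Gc$ of functions on $\Omega$ bounded by one. We require it to contain the
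indicators of a generating algebra and the functions $e(ky)\circ\pi$,
$k\in\N$. For $g,g'\in\Gc$ and $\tau\ne0$, put
\begin{equation*}
  \gamma_n(\tau,\zeta)=\int_\Omega e\left(-\tau(\Phi_n-nc)\right)\,
  g\circ T^n\;\overline{g'}\,d\mu .
\end{equation*}
This number does not depend on $c$. Write $|\gamma_n|^2$ as a double
integral and take the Gaussian expectation inside. This gives
\begin{equation}\label{eq:pn}
  \mathbb E|\gamma_n(\tau,\zeta)|^2\le P_n(\tau):=\iint
  \exp\left(-2\pi^2\tau^2|Z_{|n|}(p)-Z_{|n|}(p')|^2\right)dp\,dp',
\end{equation}
where, for $n<0$, we also used the invariance of the measure. By
Theorem~\ref{th:trans}, for large $N$,
\begin{equation*}
  \sum_{N\le n<2N}P_n(\tau)\le N^{-\delta}+N\exp(-2\pi^2\tau^2\ln^2N).
\end{equation*}
Thus $\sum_nP_n(\tau)<\infty$. Note also that $P_n(\tau)$ decreases with
$|\tau|$.

For a bounded interval $I$ and any finitely supported sequence $(u_n)$,
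Parseval's identity gives
\begin{equation}\label{eq:pars}
  \int_I\Big|\sum_ne(-n\tau c)\,u_n\Big|^2dc
  \le\left(|I|+\frac1{|\tau|}\right)\sum_n|u_n|^2 .
\end{equation}
By~\eqref{eq:pn} and~\eqref{eq:pars}, the series
\begin{equation}\label{eq:D}
  \Delta_{g,g'}(\tau,c,\zeta)=\sum_{n\in\Z}e(-n\tau c)\,\gamma_n(\tau,\zeta)
\end{equation}
converges in $L^2(\mathcal K\times\C^J)$ for every compact set
$\mathcal K\subset\{(\tau,c):\tau\ne0\}$. By a diagonal argument, there is
a subsequence of the symmetric partial sums that, for almost every
$(c,\zeta)$ and all $g,g'\in\Gc$, converges to
$\Delta_{g,g'}(\cdot,c,\zeta)$ in $L^2_{\rm loc}(\R\setminus\{0\})$.

\subsection{Absolute continuity}

Fix such a pair $(c,\zeta)$ for which $\Phi$ has a positive essential
infimum. The special flow acts by translation in $s$ on the quotient of
$\Omega\times\R$ by $(p,s)\sim(Tp,s-\Phi(p))$. Denote its Koopman group by
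$U_t$. For $g\in\Gc$ and a Schwartz function $\chi$, the formula
\begin{equation*}
  f_{g,\chi}(p,s)=\sum_{n\in\Z}g(T^np)\,\chi(s-\Phi_n(p))
\end{equation*}
defines a bounded function on the quotient. For every $F$ in its $L^2$
space, unfolding gives
\begin{equation}\label{eq:unfold}
  \langle F,f_{g,\chi}\rangle=\int_\Omega\int_\R F(p,s)\,
  \overline{g(p)\chi(s)}\,ds\,d\mu(p).
\end{equation}
So the functions $f_{g,\chi}$ span a dense subspace. Furthermore,
$U_tf_{g,\chi}=f_{g,\chi(\cdot+t)}$. Hence a spectral multiplier
$u\in C_0^\infty(\R\setminus\{0\})$ acts on $f_{g,\chi}$ by replacing
$\hat\chi$ with $u\hat\chi$. It follows that the $f_{g,\chi}$ with
$\hat\chi\in C_0^\infty(\R\setminus\{0\})$ span a dense subspace of the
orthogonal complement of the invariant functions.

For such $\chi$, formula~\eqref{eq:unfold} and Plancherel's theorem yield
\begin{equation}\label{eq:density}
  \begin{split}
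    \langle U_tf_{g,\chi},f_{g',\chi}\rangle
    &=\sum_{n\in\Z}\int_\R e(\tau t)\,|\hat\chi(\tau)|^2\,
    e(-n\tau c)\,\gamma_n(\tau,\zeta)\,d\tau\\
    &=\int_\R e(\tau t)\,|\hat\chi(\tau)|^2\,
    \Delta_{g,g'}(\tau,c,\zeta)\,d\tau .
  \end{split}
\end{equation}
The sum over $n$ converges absolutely because $|\Phi_n|$ grows at least
linearly, and the second line uses the subsequence chosen above. Taking
$g=g'$, we see that the spectral measure of $f_{g,\chi}$ is absolutely
continuous. So the spectrum is absolutely continuous on the orthogonal
complement of the invariant functions.

\subsection{The multiplicity}

Represent $U_t$ on this complement as multiplication by $e(\tau t)$ in a
direct integral over $(\R,d\tau)$. Let $g_1,\dots,g_k\in\Gc$.
By~\eqref{eq:density}, the matrix $(|\hat\chi|^2\Delta_{g_j,g_l})_{j,l}$ is,
for almost every $\tau$, the Gram matrix of $k$ vectors in the fibre over
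$\tau$. The dimension of this fibre is therefore at least the rank of
$(\Delta_{g_j,g_l}(\tau,c,\zeta))_{j,l}$.

Fix $k$. For $N\in\N$ and $1\le j\le k$, take $g_j=e(Njy)\circ\pi$. Up to a
constant factor of modulus one,
\begin{equation*}
  g_j\circ T^n\;\overline{g_l}=e\left(N(jnx+(j-l)y)\right)\circ\pi .
\end{equation*}
If $n=0$ and $j=l$, the corresponding $\gamma_n$ equals $1$. Otherwise, it
tends to $0$ as $N\to\infty$, by the Riemann--Lebesgue lemma applied to the
conditional expectation of $e(-\tau\Phi_n)$ given $\pi$. The
bound~\eqref{eq:pn} is uniform in $N$. So, by~\eqref{eq:pars} and dominated
convergence, the matrix $(\Delta_{g_j,g_l})_{j,l}$ tends to the identity in
$L^2(\mathcal K\times\C^J)$, for every $\mathcal K$ as above.

Consequently, for almost every $(\tau,c,\zeta)$, this matrix has rank $k$
for some $N$. As $k$ is arbitrary, Fubini's theorem shows that, for almost
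every $(c,\zeta)$ under consideration, the fibre is infinite dimensional
for Lebesgue almost every $\tau\in\R$. The flow has countable Lebesgue
spectrum.

Finally, $J$ depends only on $\eta_\alpha$, and so it can be taken the same
for almost all $\alpha$.\qed

\end{document}
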